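\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\vu}{\mathbf u}
\newcommand{\vh}{\mathbf h}
\newcommand{\hh}{\hat{\mathbf h}}
\newcommand{\vJ}{\hat{\mathbf J}}
\newcommand{\vn}{\mathbf n}
\newcommand{\vq}{\mathbf q}
\newcommand{\vk}{\mathbf k}
\newcommand{\vv}{\mathbf v}
\newcommand{\vd}{\mathbf d}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sS}{\mathsf S}
\newcommand{\sy}{\mathsf y}
\newcommand{\ch}{\mathsf c}
\newcommand{\ang}[1]{\langle #1\rangle}
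\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp stability condition for plasma-vacuum interfaces]{The sharp stability condition for the plasma-vacuum interface problem in ideal incompressible MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine exactly the smooth initial states at which the three-dimensional plasma-vacuum interface problem for ideal incompressible magnetohydrodynamics is locally well-posed. Both magnetic fields may have zeros, and the interface may have any genus. The condition concerns only the points where the two fields are collinear. It compares the Taylor coefficient with the Lie derivatives of the vacuum field along the two Alfv\'en characteristics. In particular, the problem can be well-posed although non-collinearity and the Taylor sign condition fail at the same point: magnetic shear compensates for the wrong sign up to an explicit threshold, and a fast rotation of the vacuum field compensates for it entirely.
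\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem}

A magnetically confined plasma is separated from the wall of its vessel by a vacuum layer, which carries a magnetic field of its own. We study the motion of the interface $\Gamma_t$ between the plasma region $\Omega_t$ and the vacuum region $\Omega_t^+$. The velocity $\vu$, the magnetic field $\vh$ and the total pressure $p$ of the plasma satisfy
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\p_t\vu+\vu\cdot\nabla\vu-\vh\cdot\nabla\vh+\nabla p=0,\\
&\p_t\vh+\vu\cdot\nabla\vh-\vh\cdot\nabla\vu=0,\qquad \dv\vu=\dv\vh=0
\end{aligned}\right.\quad\text{in }\Omega_t,
\end{equation}
and the vacuum field satisfies
\begin{equation}
\dv\hh=0,\qquad\curl\hh=0\quad\text{in }\Omega_t^+.
\end{equation}
Let $\vn$ be the unit normal of $\Gamma_t$ pointing into the vacuum. The interface has normal velocity $\vu\cdot\vn$, and
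\begin{equation}
p=\tfrac12|\hh|^2,\qquad\vh\cdot\vn=\hh\cdot\vn=0\quad\text{on }\Gamma_t.
\end{equation}

We allow two kinds of vessel. The first is the slab $\mathbb T^2\times(-1,1)$ of \cite{SWZ}, with the plasma resting on the bottom $\Gamma^-$ and the vacuum bounded by the top $\Gamma^+$. The second is a bounded domain of $\R^3$ with smooth connected boundary $\Gamma^+$, which the plasma does not touch; then $\Gamma^-=\emptyset$. In both cases we assume that the closed vacuum region is diffeomorphic to $\Gamma^+\times[0,1]$. Spherical and toroidal plasmas are thus included. On the walls, whose normal is also denoted by $\vn$,
\begin{equation}\label{wall}
\vu\cdot\vn=\vh\cdot\vn=0\quad\text{on }\Gamma^-,\qquad\hh\times\vn=\vJ\quad\text{on }\Gamma^+.
\end{equation}
The coil current $\vJ(t)$ is a given smooth tangential field with zero surface divergence.

A \emph{state} is a smooth triple $(\Gamma_0,\vu_0,\vh_0)$ in which $\vu_0,\vh_0$ are divergence free and tangent to $\Gamma^-$, and $\vh_0$ is tangent to $\Gamma_0$. A state and the current $\vJ$ determine $\hh$, $\p_t\hh$ and $p$ at $t=0$ through elliptic problems. We ask for which states the Cauchy problem for \eqref{mhd}--\eqref{wall} is well-posed.

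\subsection{Backgrounds}

Two stability conditions were proposed by Trakhinin \cite{Tr1}. One is the non-collinearity condition
\begin{equation}\label{nc}
|\vh\times\hh|>0\quad\text{on }\Gamma_0,
\end{equation}
and the other is the Taylor sign condition
\begin{equation}\label{rt}
\fa:=\p_{\vn}\big(\tfrac12|\hh|^2-p\big)>0\quad\text{on }\Gamma_0.
\end{equation}
Under \eqref{nc}, the compressible problem was solved by Secchi and Trakhinin \cite{ST}, the linearized incompressible problem by Morando, Trakhinin and Trebeschi \cite{MTT}, and the problem \eqref{mhd}--\eqref{wall} by Sun, Wang and Zhang \cite{SWZ}. Liu and Xin \cite{LX} removed the graph assumption and treated surface tension; see also \cite{Zh}. Note that \eqref{nc} can hold only if the interface is a torus.

When $\hh\equiv0$, the theory under \eqref{rt} is well developed \cite{HL1,GW,IPTT}, and there are examples of ill-posedness with the opposite sign \cite{Eb,HL2}. The case of \eqref{rt} with a nontrivial vacuum field is pointed out as open in \cite{SWZ}. As observed in \cite{LX}, the energy identity then contains a derivative along $(\p_t+\vu\cdot\nabla)\hh-\hh\cdot\nabla\vu$, which the energy does not control. There are results with axial symmetry \cite{Gu} and in two dimensions \cite{LiLu}.

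Trakhinin \cite{Tr2} showed that the compressible problem with frozen coefficients is ill-posed exactly when \eqref{nc} and \eqref{rt} both fail. He conjectured well-posedness whenever \eqref{rt} holds at the points where \eqref{nc} fails. The conjecture is stated for the incompressible problem as well in \cite{Tr3}. We shall see that the frozen coefficients miss two stabilizing mechanisms, so that the well-posed states form a strictly larger set.

\subsection{Main result}

On $\Gamma_0$ define the tangential fields
\[
\vk^\pm=\big(\p_t+(\vu\pm\vh)\cdot\nabla\big)\hh-\hh\cdot\nabla(\vu\pm\vh).
\]
Let $\Sigma$ be the set of pairs $(x,\vq)$, where $x\in\Gamma_0$ and $\vq$ is a unit tangent vector at $x$ with $\vq\cdot\vh=\vq\cdot\hh=0$. It lies over the points where \eqref{nc} fails. Put
\[
\fe(x,\vq)=(\vk^+\cdot\vq)(\vk^-\cdot\vq).
\]
The stability condition is the following:
\begin{equation}\label{S}
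\fa+\sqrt{-\fe}>0\quad\text{at every point of }\Sigma\text{ where }\fe\le0.
\end{equation}

A state near a given one is represented on the fixed domain $\Omega_0$ by a triple $\vd=(\eta_0,\eta_1,b)$. Here $\eta_0$ is an embedding of $\overline\Omega_0$ onto the new plasma region, close to the identity and preserving $\Gamma^-$; $\eta_1$ is the new velocity composed with $\eta_0$; and the vector field $b$ is the pull-back of the new magnetic field. A solution is represented by its flow map $\eta$, with $\eta(0)=\eta_0$. The next definition follows \cite{Me,LNT} in allowing any finite loss of derivatives.

\begin{definition}\label{def}
The problem is \emph{well-posed at a state} if there are $T,C>0$, an integer $k$, an exponent $\vartheta>\frac12$ and a $C^\infty$ neighborhood of the state, such that to each state $\vd$ in the neighborhood one can assign a smooth solution $\eta$ on $[0,T]$ with
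\begin{equation}\label{holder}
\|\eta-\eta'\|_{C^3([0,T]\times\overline\Omega_0)}\le C\|\vd-\vd'\|_{C^k}^{\vartheta}.
\end{equation}
\end{definition}

\begin{theorem}\label{main}
The problem \eqref{mhd}--\eqref{wall} is well-posed at a state if and only if the state satisfies \eqref{S}. In that case the smooth solution on $[0,T]$ is unique, it depends smoothly on the state in the $C^\infty$ topology, and \eqref{holder} holds with $\vartheta=1$.
\end{theorem}

Nothing is assumed about the geometry of $\Sigma$ or about the zeros of $\fe$. Trakhinin's condition implies \eqref{S}, so it is sufficient, but it is not necessary. In fact, the coils can remove the short-wave Rayleigh--Taylor instability altogether.

\begin{corollary}\label{coil}
Consider any state and any current $\vJ(0)$ for which $\hh$ has no zeros on $\Gamma_0$. Then $\p_t\vJ(0)$ can be chosen so that the problem is well-posed at this state.
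\end{corollary}

\begin{remark}
Let $\varkappa=(\vh\times\hh)\cdot\vn$ and $D_t=\p_t+\vu\cdot\nabla$. Since $\v h$ is transported by the flow, on $\Sigma$ one has
\[
|\vh|^2\fe=(D_t\varkappa)^2-(\vh\cdot\nabla\varkappa)^2.
\]
Suppose that a smooth solution reaches a first time at which \eqref{nc} fails, and that $D_t\varkappa\ne0$ at the collinear points. These points are extrema of $\varkappa$, so $\fe>0$ there. Hence the solution continues past that time, whatever the sign of $\fa$.
\end{remark}

\begin{remark}
Here are two examples in the slab, with $\Gamma_0=\{x_3=0\}$.

(1) \emph{Shear.} Let $\hh=(1,0,0)$, with $\vJ$ constant, and let $\vu_0=0$, $\vh_0=(0,\sin x_1,0)$ near $\Gamma_0$. Then $\fe=-1$ on $\Sigma$. The problem is well-posed if and only if $\fa>-1$ on the lines $\sin x_1=0$.

(2) \emph{Rotation.} Let $\vJ=(\cos\omega t,\sin\omega t,0)\times\vn$ with $\omega\neq0$, and let $\vu_0,\vh_0$ vanish near $\Gamma_0$. Then $\fe=\omega^2$, and the problem is always well-posed.

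By Lemma \ref{lower}, the value of $\fa$ at a given point can be lowered by any amount in both examples. The two mechanisms are related to Suydam's criterion \cite{Su} and to dynamic stabilization \cite{We} in plasma physics.
\end{remark}

\begin{remark}
The theorem concerns smooth states. We make no claim about optimal Sobolev regularity. When \eqref{S} fails, we disprove well-posedness in the sense of Definition \ref{def}; individual states may still have smooth solutions.
\end{remark}

We now describe the proof. The normal displacement $f$ of the linearized problem satisfies
\begin{equation}\label{intro}
D_t^2f-(\vh\cdot\nabla)^2f-(\hh\cdot\nabla)^2f+\fa|D|f=\text{lower order terms}.
\end{equation}
This equation has double characteristics on $\Sigma$. They are effectively hyperbolic where $\fe>0$, and \eqref{S} is the strict form of the trace condition of Ivrii--Petkov \cite{IP} and H\"ormander \cite{Ho1}. The well-posedness theory that we know of either assumes effective hyperbolicity \cite{Iw} or imposes geometric conditions on the double characteristic set and on its changes of type \cite{Ni1,Ni2,BN}. Such conditions need not hold here, and \eqref{intro} is moreover coupled to the vorticity.

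We estimate the wave action, that is, the energy divided by the time frequency, in place of the energy. The action changes only when waves tunnel between positive and negative time frequencies. In a suitable Lorentz frame for the two Alfv\'en directions, the tunneling is bounded by an arbitrarily high power of $\max(\fe,0)$. Where $\fe>0$, it is absorbed by a multiplier of Morawetz type. The resulting estimate loses no derivatives in the action norm, so it is stable under the coupling. The nonlinear problem is then solved by the Nash--Moser theorem in Lagrangian coordinates, as in Lindblad \cite{Li}. The necessity of \eqref{S} is proved by an asymptotic construction in the manner of \cite{IP,Ho1}.

Section \ref{s2} collects elliptic facts, and Section \ref{s3} derives the linearized system. The main estimate is proved for a model equation in Section \ref{s4} and is transferred to the linearized system in Section \ref{s5}. Sections \ref{s6} and \ref{s7} prove the sufficiency and the necessity of \eqref{S}.

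\section{Lagrangian coordinate and Dirichlet-Neumann operator}\label{s2}

Write $\Gamma=\Gamma_0$. Let $\eta(t)$ be embeddings of $\overline\Omega_0$ close to the identity. We extend them to $\Omega_0^+$ by extending $(\eta-\mathrm{id})|_\Gamma$ constantly along normals and cutting off. Let $G$ be the pull-back of the Euclidean metric. The operators $\dv$ and $\Delta$, the normal $\vn$, adjoints, and the mean value $\ang{\cdot}$ over $\Gamma$ all refer to $G$. Vector fields and one-forms are identified by $G$.

By \eqref{wall}, the tangential part of $\hh$ on $\Gamma^+$ is a given closed one-form. Since the vacuum region is a product, this form has a closed extension, unique up to $d\psi$ with $\psi|_{\Gamma^+}=0$. The function $\psi$ is fixed by a mixed problem for $\Delta$. Thus $\hh$ is a function of $\eta$. We denote by $Y(t)$ the vector field on $\Gamma$ which is the pull-back of $\hh$, and we put $\hat p=\frac12|Y|_G^2$.

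For $\psi$ on $\Gamma$, let $\cN\psi$ be the derivative $\p_\vn$ of its harmonic extension to $\Omega_0$ with zero Neumann data on $\Gamma^-$. Let $\cN_+\psi$ be the derivative $-\p_\vn$ of its harmonic extension to $\Omega_0^+$ vanishing on $\Gamma^+$. Then $\cN_+$ is positive and invertible. We write $|D|$ for a fixed quantization of the symbol $|\xi|_G$ on $\Gamma$.

All coefficients below depend on $\eta$, on the pressure $p$ and on the field $b$. Put $N_k=1+\|(\eta,p,b)\|_{C^k}$. The letter $d$ denotes a fixed integer, which may be increased finitely many times, and constants may depend on a bound for $N_{2d}$. A family of operators $Q(t)$ is \emph{tame of order $r$} if, for $s\ge1$ and $j\ge0$,
\[
\|(\p_t^jQ)u\|_{H^s}\le C_{s,j}\big(N_{j+d}\|u\|_{H^{s+r}}+N_{s+j+d}\|u\|_{H^{1+r}}\big).
\]
We use the following standard facts.

\begin{lemma}\label{tame}
\begin{enumerate}
\item The solution operators of the Dirichlet, Neumann and mixed problems for $\Delta$ are tame, with the usual gain of derivatives. The map $\eta\mapsto\hh\circ\eta$ is smooth tame in the sense of \cite{Ha}.
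\item Pseudo-differential operators on $\Gamma$ whose symbols are smooth functions of finitely many derivatives of the coefficients are tame, and so are the remainders in their calculus. If $Q$ is such an operator of order one and $\ang\nabla^2$ is a fixed operator $1-\Delta$ on $\Gamma$, then for $1\le s\le2$,
\[
\|[\ang\nabla^{2k},Q]u\|_{H^s}\le C_k\big(\|u\|_{H^{s+2k}}+N_{2k+d}\|u\|_{H^s}\big).
\]
The same bound holds for $[Q,[\ang\nabla^{2k},Q]]$ if $Q$ is a vector field.
\item $\cN$ and $\cN_+$ are classical pseudo-differential operators, and $\cN-|D|$, $\cN_+-|D|$ are tame of order zero.
\end{enumerate}
\end{lemma}

For (1) see \cite[Section II.3.3]{Ha}, and for (2) see \cite{La2}. For (3) see \cite[Chapter 7]{Ta} and \cite{La1}; the tame bound follows by subtracting the Poisson integral with frozen coefficients from the harmonic extension and applying (1), (2) to the remainder.

\begin{lemma}\label{shape}
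Let $\dot\eta$ be a variation of $\eta$ with normal component $f$ on $\Gamma$. Then
\[
\dot{\hat p}=\dot\eta\cdot\nabla_x\big(\tfrac12|\hh|^2\big)+Y\cN_+^{-1}Y^*f,\qquad Y^*f=-\dv_\Gamma(fY).
\]
\end{lemma}

\begin{proof}
The Eulerian variation of $\hh$ is $\nabla\psi$, with $\psi$ harmonic and zero on $\Gamma^+$. The flux form of $\hh$ is closed, and its pull-back to $\Gamma$ vanishes. Varying this identity by Cartan's formula gives $\p_\vn\psi=\dv_\Gamma(fY)$. Hence $\psi|_\Gamma=\cN_+^{-1}Y^*f$ and $\hh\cdot\nabla\psi=Y\cN_+^{-1}Y^*f$.
\end{proof}

\section{Reformulation of the problem}\label{s3}

\subsection{The Lagrangian system}

Let $X=b\cdot\nabla$. This vector field is independent of $t$ and tangent to $\p\Omega_0$. The induction equation says that $\vh\circ\eta=X\eta$. Writing $p$ for $p\circ\eta$, the problem becomes
\begin{equation}\label{lag}
\p_t^2\eta-X^2\eta+(\nabla\eta)^{-T}\nabla p=0,\qquad\p_t^2\det\nabla\eta=0\quad\text{in }\Omega_0,
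\end{equation}
with $p=\hat p$ on $\Gamma$, $\eta_3=-1$ on $\Gamma^-$, and $(\eta,\p_t\eta)|_{t=0}=(\eta_0,\eta_1)$. The fields $\vk^\pm$ correspond to the commutators $[\p_t\pm X,Y]$.

\subsection{The linearized system}

Let $(\eta,p)$ satisfy the boundary conditions, but not necessarily \eqref{lag}. Define $\fa$ by \eqref{rt}. For a variation $(\dot\eta,\dot p)$, introduce the one-form $\zeta=(\nabla\eta)^T\dot\eta$ and Alinhac's good unknown \cite{Al}, $\pi=\dot p-\dot\eta\cdot\nabla_xp$. The variation of $\nabla_xp$ is $\nabla_x\pi+(\nabla_x^2p)\dot\eta$, and that of $\log\det\nabla\eta$ is $\dv\zeta$. Since $\frac12|\hh|^2-p$ vanishes on the interface, its gradient there is $\fa\vn$. By Lemma \ref{shape}, the linearized system with sources is
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\Box\zeta+d\pi=\ell(\zeta)+F,\qquad\dv\zeta=F'&&\text{in }\Omega_0,\\
&\pi=\cA\zeta_\vn+F''\ \text{ on }\Gamma,\qquad\zeta_\vn=0\ \text{ on }\Gamma^-,
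\end{aligned}\right.
\end{equation}
where $\zeta_\vn=\zeta(\vn)$ and
\[
\Box=\p_t^2-\cL_X^2,\qquad\cA=\fa+Y\cN_+^{-1}Y^*.
\]
Here $\cL_X$ is the Lie derivative, so $\Box$ commutes with $d$. The term $\ell(\zeta)$ is a combination of $\p_t\zeta,\cL_X\zeta,\zeta$ with smooth matrix coefficients. The operator $\cA$ is symmetric.

Consider \eqref{lin} with zero Cauchy data and $F'=O(t^2)$. We may assume $F'=F''=0$. Indeed, it suffices to subtract from $\zeta$ the differential of a solution of $\Delta\varphi=F'$ with mixed boundary conditions, and then to subtract from $\pi$ an extension of the boundary source.

\subsection{Evolution of the interface}

We use Weber's decomposition $\zeta=w+d\varphi$, $\pi=-\Box\varphi$. Given a one-form $w$ on $\Omega_0$ and a function $f$ on $\Gamma$, let $\varphi=\cK(w,f)$ solve the Neumann problem
\[
\dv\zeta=0,\qquad\zeta_\vn=f-\ang f\ \text{ on }\Gamma,\qquad\zeta_\vn=0\ \text{ on }\Gamma^-,\qquad\ang\varphi=\ang f.
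\]
Then \eqref{lin} is equivalent to
\begin{equation}\label{weber}
\Box w=\ell(\zeta)+F\ \text{ in }\Omega_0,\qquad\Box\varphi+\cA(f-\ang f)=0\ \text{ on }\Gamma.
\end{equation}
To pass from \eqref{lin} to \eqref{weber}, solve $\Box\varphi=-\pi$ with zero data, and put $w=\zeta-d\varphi$, $f=\zeta_\vn+\ang\varphi$.

From now on $\mathbf H^s$ means $H^{s+1/2}(\Omega_0)$ for one-forms and $H^s(\Gamma)$ for functions on $\Gamma$. The operator $d\cK$ is tame of order zero in this scale. So are its iterated commutators with $\p_t$ and $\cL_X$: as $X$ is tangent to the boundary, they are obtained by differentiating the Neumann problem. Put
\[
U=(U_w,U_f),\qquad U_w=(\p_tw,\cL_Xw,w),\qquad U_f=(\p_tf,Xf,Yf,f).
\]
Then $\ell(\zeta)$ and $[\Box,d\cK](w,f)$ are tame operators of order zero applied to $U$.

Let $\tilde\cN=\cN+\ang\cdot$. We have $\tilde\cN\cK(0,f)=f$. By Lemma \ref{tame}, the operator $\tilde\cN Y\cN_+^{-1}-Y$ is tame of order zero. We apply $\tilde\cN$ to the second equation in \eqref{weber}, commute $\Box$ with $\cK$, and eliminate $\Box w$ by the first equation. This gives the equivalent system
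\begin{equation}\label{red}
\Box w=\cR_1U+F,\qquad Lf=\cR_2U+\cR_3F,
\end{equation}
where the $\cR_i$ are tame of order zero and
\begin{equation}\label{L}
L=\p_t^2-X^2-Y^2+\fa|D|.
\end{equation}

\section{Estimate for a model equation}\label{s4}

The notation of this section is local to it.

\subsection{Multipliers for the parabolic barrier}

Let $E>0$, $a,\sigma\in\R$ and $V=x^2-\sigma^2-a$. A prime denotes $E\p_x$. To real functions $(m,n,l,j)$ of $x$ we attach
\[
A=n'+l,\qquad B=\tfrac12nV'-lV-\tfrac14n'''-\tfrac12l'',
\]
and the Hermitian form
\[
\cD(g,g_1)=A|g_1|^2+m'\re(g_1\bar g)-2j\im(g_1\bar g)+(B+j')|g|^2.
\]
For $\mu>0$ and $K\ge10$, put $\kappa=K\mu$, $D=x^2+\kappa$, and
\begin{equation}\label{mnl}
n=\frac xD,\qquad l=\frac{E(x^2+\mu)}{D^2},\qquad j=0,\qquad m=\Psi(m_1),
\end{equation}
where
\[
m_1=\int_0^x\frac{2\kappa\,(x^2+\mu^2/\kappa)^{1/2}}{D^2}\,dx.
\]
The function $m_1$ depends only on $x/\sqrt\mu$. It satisfies $|m_1|>x^2/D$ for $x\ne0$, and $m_1(+\infty)>1$. We take $\delta_1>0$ with $1+2\delta_1<m_1(+\infty)$. The function $\Psi$ is smooth and odd, has slope in $[0,1]$, is the identity on $[0,1]$, and equals $1+\delta_1$ on $[1+2\delta_1,\infty)$. Thus $m$ is locally constant for large $|x|/\sqrt\mu$, and
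\begin{equation}\label{mx}
m/x\approx D^{-1/2},\qquad|xn/m|\le1-c\quad\text{for some }c>0.
\end{equation}

\begin{lemma}\label{ode}
{\rm(a)} Let $a$ range over a compact subset of $(0,\infty)$, let $E$ be bounded, and take $\mu=\sigma^2+a$. If $K$ is large, then $\cD\gtrsim E\mu D^{-1}|g|^2$.

{\rm(b)} Let $(a,E)$ range over a compact subset of $\R\times(0,\infty)$, and take $\mu=\sigma^2+1$. For suitable $K$ and $\delta_1$, the functions \eqref{mnl} can be changed on a bounded set of $(x,\sigma)$, smoothly in all variables, so that $\cD$ is positive definite everywhere.
\end{lemma}

\begin{proof}
If $V=x^2-\mu$, then
\[
A=\frac{E(\kappa+\mu)}{D^2},\qquad B=\frac{E(\kappa x^2+\mu^2)}{D^2}-E^3\p_x^2\Big(\frac1{4D}+\frac\mu{2D^2}\Big).
\]
The second derivative is at most $3x^2/D^3$. Choose $K$ so that $3E^2/\kappa\le\mu/4$. Then
\[
B\ge\Big(1-\frac1{4K}\Big)\frac{E(\kappa x^2+\mu^2)}{D^2},\qquad4AB\ge\Big(1+\frac1K\Big)\Big(1-\frac1{4K}\Big)(m_1')^2.
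\]
Since $|m'|\le m_1'$, this proves (a).

In (b), $B$ has the additional term $(a-1)l$. For large $\mu_0$, the last two inequalities persist on $\{\mu\ge\mu_0\}$ with $2K$ in place of $4K$. If $\mu\le2\mu_0$ and $|x|$ is large, then $m'=0$, and $B>0$ provided $K>2|a-1|+1$. So $\cD$ is positive definite in these two regions.

Let $\mu\le2\mu_0$. On the two-dimensional space of solutions of $g''+Vg=0$, consider the Hermitian forms
\[
Q(x)=m\im(\bar gg')+\tfrac n2(|g'|^2+V|g|^2)+(l+\tfrac{n'}2)\re(\bar gg')+(j-\tfrac{l'}2-\tfrac{n''}4)|g|^2.
\]
Differentiation gives $Q'=\cD(g,-ig')$. Every smooth family of Hermitian forms on this space comes from a unique quadruple $(m,n,l,j)$.

As $x\to\pm\infty$, we have $g\sim|x|^{-1/2}(c_\pm e^{i\phi}+d_\pm e^{-i\phi})$, where $\phi'=\sqrt V$, and the expansion can be differentiated. Therefore
\[
Q(+\infty)-Q(-\infty)=\sum_\pm\big((2+\delta_1)|c_\pm|^2-\delta_1|d_\pm|^2\big).
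\]
A nonzero solution with $c_+=c_-=0$ would be a wave crossing the barrier without reflection. This is impossible, since the transmission probability of the parabolic barrier is $(1+e^{\pi(\sigma^2+a)/E})^{-1}<1$; see \cite[\S50, Problem 4]{LL}. Hence, for small $\delta_1$ and large $x_0$, the form $Q(x_0)-Q(-x_0)$ is positive definite, uniformly in the parameters.

We now replace $Q'$ on $[-x_0,x_0]$ by $\omega_1Q'+\omega_2\Delta$. The cutoff $\omega_1\geq0$ equals one near $\pm x_0$ and has small support. The function $\omega_2$ is positive inside the interval, is flat at its ends, and has integral $E$. The constant form $\Delta$ is chosen so that $Q(\pm x_0)$ are unchanged; it is positive definite if the support of $\omega_1$ is small. The new family is strictly increasing. On $\mu_0\le\mu\le2\mu_0$ the old family is also strictly increasing, so we can join the two by a cutoff in $\sigma$.
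\end{proof}

\subsection{The model operator}

We work on $\R^4$, with variables $(t,r,y)\in\R\times\R\times\R^2$, and use the semiclassical Weyl quantization $q\mapsto q^w$ with parameter $\hbar$. The symbols of $\hbar D_t,\hbar D_r,\hbar D_y$ are $\tau,\varrho,\xi$. Put
\[
Z_\pm=\tau\pm\varrho,\qquad\Upsilon=Z_++Z_-,\qquad R=(1+\tau^2+\varrho^2)^{1/2}.
\]
The class $S(R^k)$ consists of symbols all of whose derivatives are $O(R^k)$. In $S_\delta(R^k)$, each derivative may lose $\hbar^{-\delta}$; we fix $\delta=1/100$.

Besides the calculus \cite[Chapter 4]{Zw}, we use two lower bounds. A nonnegative matrix symbol in $S_\delta(1)$ has quantization $\ge-C\hbar^{1-2\delta}$ (sharp G\aa rding). A nonnegative scalar symbol has quantization $\ge-C\hbar^{2-4\delta}$ (Fefferman--Phong). Both hold also with $\delta=0$ and with powers of $R$ as weights \cite[Section 18.6]{Ho2}. All constants depend on finitely many symbol seminorms.

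A symbol is \emph{slow} if it is a function of $(t,r,y,\hbar\xi)$ that is bounded with all its derivatives. Let $\sy$ and $a$ be real slow symbols. For $\gamma\ge1$, put $\nu=\gamma\hbar$ and
\[
P=\sY^2-V^w+i\nu\Upsilon,\qquad\sY=\hbar^{-1}\sy^w,\qquad V=Z_+Z_--a.
\]
Let $H=\{\sy,\cdot\}$ be the Hamilton field of $\sy$, so that $i[\sY,q^w]$ equals $(Hq)^w$ up to terms of second order. The symbols $\alpha_\pm=HZ_\pm=-(\p_t\pm\p_r)\sy$ are slow. We put $e=\alpha_+\alpha_-$ and $e_+=\max(e,0)$.

\begin{proposition}\label{model}
Suppose that for some $c_0>0$, at each point one of the following holds:
\[
{\rm(i)}\ a\ge c_0;\qquad{\rm(ii)}\ e\le-c_0\ \text{and}\ a+\sqrt{-e}\ge c_0;\qquad{\rm(iii)}\ e\ge c_0.
\]
Then there are $C,\gamma_0$ such that, for $\gamma\ge\gamma_0$, $\hbar\le\hbar_0(\gamma)$ and Schwartz functions $g$,
\begin{equation}\label{modelest}
\gamma^{1/2}\|\ang\tau^{-1/2}(Rg,\sY g)\|\le C\hbar^{-1}\|\ang\tau^{-1/2}Pg\|,
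\end{equation}
where $\|\cdot\|$ is the $L^2$ norm and $\ang\tau=(1+\tau^2)^{1/2}$.
\end{proposition}

\begin{proof}
Put
\[
\|g\|_*^2=\|R^{1/2}g\|^2+\|R^{-1/2}\sY g\|^2,\qquad\cE=\hbar\|g\|_*^2+\hbar^{-1}\|R^{-1/2}Pg\|^2.
\]
The main task is to prove
\begin{equation}\label{goal}
\nu\|g\|_*^2\le C\cE
\end{equation}
with $C$ independent of $\gamma$. Throughout, $\gamma$ is fixed and $\hbar$ is small, so $\nu\hbar^{1/2}\le\hbar$.

If $\chi$ is slow, then $\|R^{-1/2}[P,\chi^w]g\|\lesssim\hbar\|g\|_*$. We apply a partition of unity made of functions of $(a,\alpha_+,\alpha_-)$. It then suffices to treat $g$ microlocalized where one of (i)--(iii) holds, with $c_0/2$ in place of $c_0$. In cases (ii) and (iii) we may also fix the sign of $\alpha_+$. The symbols below need only be defined in this region; cutting them off produces errors $O(\hbar^\infty)$.

\smallskip
\textbf{Step 1.} Multiplier identities.

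For a real quadratic polynomial in an indeterminate $z$, write
\[
\cQ[Az^2+Mz+B]=\ang{A^w\sY g,\sY g}+\re\ang{M^w\sY g,g}+\ang{B^wg,g}.
\]
Let $m\in S_\delta(1)$ and $n,l\in\hbar^{-\delta}S_\delta(R^{-1})$ be real. Up to errors $O(\hbar\|g\|_*^2)$,
\begin{align}
\re\ang{Pg,l^wg}&=\cQ\big[l(z^2-V)-\tfrac12H^2l\big],\label{I1}\\
\im\ang{Pg,m^wg}&=\cQ\big[(Hm)z+\nu\Upsilon m-\tfrac\hbar2\{V,m\}\big],\label{I2}\\
\im\ang{Pg,\tfrac12(n^w\sY+\sY n^w)g}&=\cQ\big[(Hn)z^2+\tfrac12nHV-\tfrac14H^3n\notag\\
&\hspace{3em}+\nu\Upsilon nz-\tfrac\hbar2\{V,n\}z\big].\label{I3}
\end{align}
These follow from $\frac12(l^w\sY^2+\sY^2l^w)=\sY l^w\sY+\frac12[\sY,[\sY,l^w]]$ and from $2\im\ang{P_0g,Mg}=\ang{i[P_0,M]g,g}$ for symmetric $P_0,M$.

The left side of \eqref{I2} is $O(\cE)$. The left sides of \eqref{I1} and \eqref{I3} are $O(\cE)$ if $l,n\in S(R^{-1})$, and in general they are $O(\cE)$ after multiplication by $\nu$. If $m\in S(1)$ and $n\in S(R^{-1})$, the terms with $\{V,\cdot\}$ are also $O(\cE)$.

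We write $\p=\alpha_+\p_{Z_+}+\alpha_-\p_{Z_-}$, acting with all slow symbols held fixed. Since $H$ maps slow symbols to $\hbar$ times slow symbols, $H-\p$ gains a factor $\hbar$ on the functions of $Z_\pm$ and of slow symbols used below.

\smallskip
\textbf{Step 2.} Lorentz frames.

Given $\varsigma>0$, define $x,\sigma,\ch,v$ by
\[
Z_+=\varsigma(x+\sigma),\qquad Z_-=\varsigma^{-1}(x-\sigma),\qquad\ch=\tfrac12(\varsigma+\varsigma^{-1}),\qquad v=\frac{\varsigma-\varsigma^{-1}}{\varsigma+\varsigma^{-1}}.
\]
Then $V=x^2-\sigma^2-a$ and $\Upsilon=2\ch(x+v\sigma)$. For any real $k$,
\begin{equation}\label{dec}
\Upsilon(x+kz)+\ch(z^2-V)=\ch\big((x+v\sigma+kz)^2+(1-v^2)\sigma^2+(1-k^2)z^2+a\big).
\end{equation}
Where $e\neq0$, the \emph{exact frame} is given by $\varsigma=|\alpha_+/\alpha_-|^{1/2}$. In it,
\[
\p x=\pm\sqrt e,\ \ \p\sigma=0\quad\text{if }e>0;\qquad\quad\p x=0,\ \ \p\sigma=\pm\sqrt{-e}\quad\text{if }e<0.
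\]

\smallskip
\textbf{Step 3.} The region $e>0$.

Use the exact frame and the functions of Lemma \ref{ode} with $E=\sqrt e$. Where $\p x<0$, change the signs of $n$ and $j$, which corresponds to replacing $\sY$ by $-\sY$. Let $l_2=\ch m/x$, with $m$ given by \eqref{mnl}.

In case (iii), all these functions are symbols in the classes without $\delta$. Add \eqref{I1}--\eqref{I3}, then $\nu$ times \eqref{I1} for $l_2$, and finally the identity
\[
\ang{(Hj)^wg,g}-2\im\ang{j^w\sY g,g}=O(\hbar^2\|g\|^2).
\]
We find that the quantization of the form
\begin{equation}\label{form}
\cD+\nu\big(\Upsilon(m+nz)+l_2(z^2-V)-\tfrac12\p^2l_2\big),
\end{equation}
evaluated on $(g,\sY g)$, is $O(\cE)$. By \eqref{dec} with $k=xn/m$ and by \eqref{mx}, the coefficient of $\nu$ is $\gtrsim R+z^2/R$ for large $R$. For bounded $R$, the positive definite form $\cD$ dominates, as $\nu$ is small. The sharp G\aa rding inequality gives \eqref{goal} in case (iii).

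In case (i), the frame degenerates as $e\to0$. However, $\varsigma^{\pm1}\lesssim e^{-1/2}$ and $eR^2\lesssim D\lesssim R^2/e$, so each derivative costs only a fixed power of $1/e$. We multiply $m,n,l,l_2$ by $e_+^N$. For a large absolute constant $N$, the products satisfy as many estimates of the classes without $\delta$ as the calculus requires. The same computation applies to $e_+^N$ times \eqref{form}. Put $\fd=e_+^{N+1}\mu/D$, and note that
\begin{equation}\label{dlow}
\fd\gtrsim e_+^{N+2}R^{-2}\ \text{ everywhere},\qquad\fd\gtrsim e_+^{N+1}\ \text{ on }\{V\le0\}.
\end{equation}
By Lemma \ref{ode}(a), $e_+^N\cD\gtrsim\fd|g|^2$. By \eqref{dec}, the coefficient of $\nu$ is nonnegative except for the term $e_+^N\p^2l_2=O(e_+R^{-2})$. Distinguishing $e\le1/\gamma$ from $e>1/\gamma$, we have $\nu e_+R^{-2}\le\hbar+o(1)\fd$. Therefore
\begin{equation}\label{diss}
\cQ[\fd]\le C\cE.
\end{equation}
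In case (ii) we put $\fd=0$.

\smallskip
\textbf{Step 4.} Tunneling between the two signs of the frequency.

From now on we are in case (i) or (ii). Let $\varepsilon=\hbar^{\delta/3}$ and $\varpi=\sqrt{e_+}+\varepsilon$. In case (ii), use the exact frame. In case (i), use
\[
\varsigma=(a_+/a_-)^{1/2},\qquad a_\pm=(\alpha_\pm^2+\varepsilon^4)^{1/2}.
\]
In both cases
\begin{equation}\label{frame}
|\p x|\lesssim\varpi,\qquad|\p\sigma|\lesssim1,\qquad\varsigma^{\pm1}\lesssim\varepsilon^{-1}.
\end{equation}
To check the first bound in case (i), write $2\p x=\sqrt{a_+a_-}\,(\alpha_+/a_++\alpha_-/a_-)$. If $e\ge0$, use $a_+a_-\le e+C\varepsilon^2$. If $e<0$, the sum in parentheses is at most $\varepsilon^2/\min a_\pm$ in modulus, and $\min a_\pm\ge\varepsilon^2$.

In case (i), let $\theta=0$ and $\tilde a=a$. In case (ii), fix $\theta\in(0,1)$ so that $\tilde a=a+\theta^2\sqrt{-e}$ has a positive lower bound. Put
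\[
\rho=\big(1+\varepsilon^2(x^2+\sigma^2)\big)^{1/2},\qquad u=x/\rho,
\]
so that $\varepsilon^2R\lesssim\rho\lesssim R$. Choose $u_0>0$ so small that
\begin{equation}\label{strip}
4x^2\le(1-\theta)\sigma^2+\tilde a\quad\text{in the strip }|u|\le3u_0.
\end{equation}
Let $\Lambda_0$ be smooth, even and positive, with $\Lambda_0(u)=|u|$ for $|u|\ge u_0$. Let $\chi\in C_c^\infty(-3u_0,3u_0)$ take values in $[0,1]$ and equal one on $[-2u_0,2u_0]$. Define
\[
\Lambda=\rho\Lambda_0(u),\qquad m_0=x/\Lambda,\qquad q=\rho^{-1/2}\chi(u)^J,
\]
where $J\ge\max(N+1,150)$ is fixed. Then $m_0=\operatorname{sgn}x$ for $|u|\ge u_0$, and $\Lambda\approx|x|+\rho$. Each derivative of these symbols costs at most $\varepsilon^{-3}=\hbar^{-\delta}$. In particular, $m_0\in S_\delta(1)$ and $q^2,\ch/\Lambda\in\hbar^{-\delta}S_\delta(R^{-1})$. We claim that
\begin{equation}\label{tunnel}
I:=\|q^w\sY g\|^2+\|(\rho q)^wg\|^2\le C\cE.
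\end{equation}

In case (ii) we need the uncertainty principle
\[
|\ang{i[\sY,\sigma^w]g_0,g_0}|\le\|\sY g_0\|^2+\|\sigma^wg_0\|^2.
\]
Take $g_0=q^wg$, commute $\sY$ with $q^w$, and use $H\sigma=\pm\sqrt{-e}+O(\hbar R)$. This gives
\begin{equation}\label{unc}
\theta\,\cQ[q^2\sqrt{-e}]\le\cQ\big[q^2(z^2+\sigma^2)+C(Hq)^2\big]+C\cE.
\end{equation}
Hence, in both cases, \eqref{I1} with $l=q^2$ yields
\[
\cQ\big[q^2\big((1-\theta)(z^2+\sigma^2)+\tilde a-x^2\big)-C(Hq)^2-\tfrac12H^2(q^2)\big]\le|\ang{Pg,(q^2)^wg}|+C\cE.
\]
Factoring $q^2=(q/\rho)(\rho q)$, we bound the pairing on the right by
\[
C\hbar^{-\delta}\|R^{-1/2}Pg\|\big(I^{1/2}+\hbar^{1/2}\|g\|_*\big).
\]
By \eqref{strip}, $(1-\theta)\sigma^2+\tilde a-x^2\gtrsim\rho^2$ on the support of $q$. By \eqref{frame} and Young's inequality, for any $\epsilon>0$,
\[
(Hq)^2+|H^2(q^2)|\le C\varpi^2\rho^{-1}\chi^{2J-2}\le\epsilon\rho^2q^2+C_\epsilon\varpi^{2J}.
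\]
In the strip, $\varpi^{2J}\lesssim\fd+\hbar$, by \eqref{dlow} and the choice of $J$. The Fefferman--Phong inequality, applied to the coefficient of $z^0$, now gives $I\lesssim\cQ[\fd]+\cE$. Together with \eqref{diss}, this proves \eqref{tunnel}.

The symbols $Hm_0$ and $\hbar\{V,m_0\}/\rho$ belong to $S_\delta(1)$ and are supported in $|u|\le u_0$, where $\rho q^2=1$. Two steps of symbolic division therefore give
\[
(Hm_0)^w=(\rho q)^wb_1^wq^w,\qquad\hbar\{V,m_0\}^w=(\rho q)^wb_2^w(\rho q)^w,
\]
with $b_1,b_2\in S_\delta(1)$, modulo $\hbar^{3/2}S_\delta(1)$ and $\hbar^{3/2}S_\delta(R)$ respectively. So these terms contribute $O(I+\cE)$ to \eqref{I2}, and we obtain
\begin{equation}\label{action}
\nu\,\cQ[\Upsilon m_0]=O(\cE).
\end{equation}

\smallskip
\textbf{Step 5.} Conclusion in case (i).

Let $F_0=x^2+2vx\sigma+\sigma^2$. Since $\ch F_0=\frac12(\varsigma^{-1}Z_+^2+\varsigma Z_-^2)$, we have $F_0\ge\min Z_\pm^2$. For a small fixed $\epsilon>0$, put $l_1=(1-\epsilon m_0\Upsilon/R)\,\ch/\Lambda$. By \eqref{dec} with $k=0$,
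\begin{equation}\label{en}
\Upsilon m_0+l_1(z^2-V)=l_1(z^2+F_0+a)+\epsilon m_0^2\Upsilon^2/R.
\end{equation}
We claim that the right side is $\gtrsim R+z^2/R$, uniformly in $\varsigma$. Let $R_1=1+|x|+|\sigma|$. Then $R_1\lesssim\ch R$, $R\lesssim\ch R_1$, and $l_1\gtrsim\ch/R_1\gtrsim1/R$. Outside the strip, $m_0^2=1$ and $1+\min Z_\pm^2+\Upsilon^2\gtrsim R^2$. Inside the strip, $F_0+a\gtrsim R_1^2$ by \eqref{strip}, so $l_1(F_0+a)\gtrsim\ch R_1\gtrsim R$. This proves the claim.

Next, \eqref{frame} gives
\[
|H^2l_1|\le Cl_1(\epsilon+\varpi^2\Lambda^{-2})+\hbar^{1/2}.
\]
If $\epsilon$ and $\varpi$ are small, the first term is at most $l_1a/2$. If $\varpi$ is bounded below, then $e\gtrsim1$ and $\ch\lesssim1$, and $l_1\Lambda^{-2}\lesssim\fd$ by \eqref{dlow}. Here we use that $\Lambda\gtrsim R$ on $\{V>0\}$.

Add $\nu$ times \eqref{I1} for $l_1$ to \eqref{action}. The sharp G\aa rding inequality gives $\nu\|g\|_*^2\lesssim\cE+\nu\cQ[\fd]$. By \eqref{diss}, this is \eqref{goal}.

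\smallskip
\textbf{Step 6.} Conclusion in case (ii).

Now $\varpi=\varepsilon$ and $|v|\le1-c$. Use \eqref{en} with $\epsilon=0$. Let $\chi_0\in C_c^\infty(-2,2)$ take values in $[0,1]$ and equal one on $[-1,1]$. For a large fixed $R_0$, put $\chi_1=\chi_0(\Lambda/R_0)$ and $\chi_2=\chi_0(\Lambda/2R_0)$.

To remove the cross term in $F_0$ where $a$ matters, take $n=2v\,\ch\,m_0\chi_2/\p\sigma$. Then
\[
\tfrac12nHV=-2vl_1\chi_2x\sigma+O(\hbar),\qquad Hn,\ H^3n=O(\varepsilon).
\]
Add to \eqref{action} $\nu$ times \eqref{I1} for $l_1$ and $\nu$ times \eqref{I3} for $n$. Then use $\nu\theta$ times \eqref{unc}, which also holds for $q=l_1^{1/2}\chi_1$. We obtain $\nu\cQ[l_1F_1]\le C\cE+o(\nu)\|g\|_*^2$, where
\[
F_1=x^2+2v(1-\chi_2)x\sigma+(1-\theta\chi_1^2)(\sigma^2+z^2)+a+\theta^2\chi_1^2\sqrt{-e}.
\]
The quadratic part of $F_1$ is positive definite uniformly in $R_0$, because $\chi_2=1$ on the support of $\chi_1$. Where $\chi_1=1$, the constant term is $\tilde a$. Elsewhere $x^2+\sigma^2\gtrsim R_0^2$ dominates the constant term. Hence $F_1\gtrsim R^2+z^2$, and \eqref{goal} follows.

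\smallskip
\textbf{Step 7.} For large $\gamma$, \eqref{goal} gives $\gamma^{1/2}\|g\|_*\lesssim\hbar^{-1}\|R^{-1/2}Pg\|$. Finally,
\[
\re\ang{Pg,\ang\tau^{-1}g}=\|\ang\tau^{-1/2}(\varrho g,\sY g)\|^2+O(\|\ang\tau^{1/2}g\|^2).
\]
Since $\ang\tau\le R$, these two relations imply \eqref{modelest}.
\end{proof}

\section{Uniform estimates for the linearized system}\label{s5}

Fix a smooth $(\eta^a,p^a,b^a)$, defined for $t$ near $0$, which satisfies the boundary conditions of \eqref{lag} and satisfies \eqref{S} at $t=0$. For $\xi\in T^*\Gamma\setminus0$, put
\[
e=\big([\p_t+X,Y]\cdot\xi\big)\big([\p_t-X,Y]\cdot\xi\big).
\]
Let $\mathcal O$ be the open conic set of $(t,y,\xi)$ where $e>0$, or $e\le0$ and $\fa|\xi|_G+\sqrt{-e}>0$. If $T$ is small, $\mathcal O$ contains the set
\[
\Sigma_T=\{0\le t\le T,\ X\cdot\xi=Y\cdot\xi=0\}.
\]
We consider all $(\eta,p,b)$ which satisfy the boundary conditions and lie in a small $C^{2d}$ neighborhood of $(\eta^a,p^a,b^a)$ on $[0,T]$. The differences are extended in time by a fixed extension operator.

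We first modify $L$. Choose a cutoff $\chi(t,y,\xi)$, homogeneous of degree zero, which equals one near $\Sigma_T$ and is supported in $\mathcal O\cap\{|t|<2T\}$. One choice serves for the whole neighborhood. Replace the symbol $\fa|\xi|_G$ by the larger symbol
\[
\mathsf a=\chi\fa|\xi|_G+(1-\chi)C_0|\xi|,
\]
where $|\xi|$ is a fixed norm and $C_0$ is large. For $0\le t\le T$, the difference has the form $q_1X\cdot\xi+q_2Y\cdot\xi$ with $q_1,q_2$ of order zero, and we put it into $\cR_2$. Next we cut off $Y$ to $|t|<3T$, leaving it unchanged for $|t|\le2T$. We also extend the $\cR_i$ with compact support in $t$.

The system \eqref{red} is then defined for all $t\in\R$ and is unchanged on $[0,T]$. By compactness, $(\mathsf a,e)$ satisfies the hypothesis of Proposition \ref{model} at every point with $|\xi|=1$.

\subsection{The interface equation}

For $\gamma\ge1$, let
\[
\cX^s=e^{\gamma t}\big(H_\gamma^{-1/2}(\R;\mathbf H^s)+L^2(\R;\mathbf H^{s-1/4})\big),
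\]
where $H_\gamma^{-1/2}$ is defined by the weight $(\gamma^2+\tau^2)^{-1/4}$. In a chart of $\Gamma$, with a Littlewood--Paley decomposition $\psi_\lambda$, $\lambda=1,2,4,\dots$, we have
\begin{equation}\label{LP}
\|u\|_{\cX^s}^2\approx\sum_\lambda\lambda^{2s}\|\psi_\lambda u\|_{\lambda,\gamma}^2,\qquad\|u\|_{\lambda,\gamma}=\|e^{-\gamma t}(\p_t+\lambda^{1/2})^{-1/2}u\|_{L^2}.
\end{equation}
Multiplication by an operator-valued Lipschitz function of $t$ is bounded on $H_\gamma^{-1/2}$, uniformly in $\gamma$. So a tame operator of order zero satisfies
\begin{equation}\label{RX}
\|Qu\|_{\cX^s}\le C_s\big(\|u\|_{\cX^s}+N_{s+d}\|u\|_{\cX^2}\big),\qquad s\ge2.
\end{equation}
All functions in the rest of this section vanish for $t<0$.

\begin{proposition}\label{scalar}
Let $s\ge2$ and $\epsilon>0$. There is $\gamma_1$ such that, for $\gamma\ge\gamma_1$ and $F\in\cX^s$, the equation $Lf=F$ has a unique solution with $U_f\in\cX^s$, and
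\[
\|U_f\|_{\cX^s}\le\epsilon\|F\|_{\cX^s}.
\]
For $s=2$, $\gamma_1$ is uniform in the above neighborhood.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Localized operators.

Take a partition of unity on $\Gamma$ subordinate to charts. Let $\phi$ be one of its functions. Let $\tilde\phi$ and $\tilde\psi_\lambda$ equal one near the supports of $\phi$ and $\psi_\lambda$. Extend $X$ from the chart to a compactly supported field on $\R^2$.

Choose cutoffs $\chi_1,\chi_2$ in $(y,\xi)$, compactly supported in the chart and in $\xi\neq0$. We require $\chi_1=1$ near the support of $\tilde\phi(y)\tilde\psi_\lambda(\lambda\xi)$ for $\lambda>1$, and $\chi_2=1$ near the support of $\chi_1$. With $C_1$ large, put
\[
\sy_0=\chi_2Y\cdot\xi,\qquad a_0=\chi_1\mathsf a+(1-\chi_1)C_1,
\]
and
\[
Y_\lambda=\lambda\sy_0^w(t,y,D/\lambda),\qquad L_\lambda=\p_t^2-X^2+Y_\lambda^2+\lambda a_0^w(t,y,D/\lambda).
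\]
The alternatives (i)--(iii) still hold: $a_0\ge\mathsf a$ on the support of $\chi_1$, and $a_0=C_1$ elsewhere.

The operator $L_\lambda$ is $\p_t^2-X^2$ plus a bounded operator, so it has a causal inverse $S_\lambda$. For large $t$ we have $Y_\lambda=0$, and $a_0$ is positive and independent of $t$. Thus, for large $\lambda$, solutions with compactly supported sources eventually grow at an exponential rate independent of $\lambda$. We claim that for any $\epsilon>0$, all large $\gamma$ and all $\lambda$,
\begin{equation}\label{dyadic}
\|(\p_t,X,Y_\lambda,\lambda^{1/2})S_\lambda F\|_{\lambda,\gamma}\le\epsilon\|F\|_{\lambda,\gamma}.
\end{equation}

\textbf{Step 2.} Proof of \eqref{dyadic}.

As $X$ may vanish, we straighten it by adding a variable. For $f=S_\lambda F$ with $F$ smooth and compactly supported, put
\[
g(t,r,y)=\chi_0(r)e^{-\gamma t}f(t,e^{rX}y),\qquad\hbar=\lambda^{-1/2},
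\]
where $\chi_0\neq0$ is a fixed cutoff. Then $X$ becomes $\p_r$, and $\sy_0,a_0$ become slow symbols $\sy,a$, transported by the cotangent flow of $X$. The product $\alpha_+\alpha_-$ of Section \ref{s4} is the transport of $e$ wherever $\chi_2=1$ locally. Away from the support of $\chi_0$, we raise $a$ and cut off $\sy$ as in Step 1.

The operator $\hbar^2L_\lambda$ becomes $P$, up to $\hbar$ times operators of order zero applied to $(\hbar X,\hbar Y_\lambda,1)f$, and up to the term $\nu^2$. These errors are absorbed in \eqref{modelest} when $\gamma$ is large and $\hbar$ is small. By density, Proposition \ref{model} gives \eqref{dyadic} for one value $\gamma=\gamma_2(\epsilon)$ and all $\lambda\ge\lambda_0$.

A causal operator that is bounded on $e^{\gamma_2t}L^2$ is bounded on $e^{\gamma t}L^2$, with no larger norm, for every $\gamma>\gamma_2$. Indeed, the bound holds on each half-line $(-\infty,t_0)$, and one integrates its square against $e^{-2(\gamma-\gamma_2)t_0}dt_0$. Since $(\p_t+\lambda^{1/2})^{\pm1/2}$ are causal, \eqref{dyadic} holds for all $\gamma\ge\gamma_2$ and $\lambda\ge\lambda_0$.

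For the finitely many $\lambda<\lambda_0$, \eqref{dyadic} holds for large $\gamma$ by the energy inequality for $\p_t^2-X^2$.

\textbf{Step 3.} Summation.

By the symbolic calculus, $L_\lambda\psi_\lambda\phi-\psi_\lambda\phi L$ is a sum of operators of order zero, concentrated at frequency $\lambda$, applied to $(X,Y,1)$. The same holds for $L\tilde\phi\tilde\psi_\lambda-\tilde\phi\tilde\psi_\lambda L_\lambda$, with $(X,Y_\lambda,1)$. The first fact, together with \eqref{LP} and \eqref{dyadic}, gives
\[
\|U_f\|_{\cX^s}\le C\epsilon\big(\|Lf\|_{\cX^s}+\|U_f\|_{\cX^s}\big).
\]
This proves the estimate and uniqueness. By the second fact, $S=\sum_{\phi,\lambda}\tilde\phi\tilde\psi_\lambda S_\lambda\psi_\lambda\phi$ satisfies $\|LS-1\|_{\cX^s\to\cX^s}\le C\epsilon$. This proves existence. For $s=2$, only a fixed number of derivatives of the coefficients has been used.
\end{proof}

\subsection{The coupled system}

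\begin{proposition}\label{linear}
For smooth $F$ on $[0,T]\times\overline\Omega_0$, the system \eqref{lin} with $F'=F''=0$ has a unique smooth solution with zero Cauchy data. It vanishes on $[0,t_0]$ if $F$ does, and for every $k$,
\begin{equation}\label{tameest}
\|(\zeta,\pi)\|_{C^k}\le C_k\big(\|F\|_{C^{k+d}}+N_{k+d}\|F\|_{C^d}\big).
\end{equation}
\end{proposition}

\begin{proof}
Extend $F$ by zero and consider \eqref{red}. We have $\Box=(\p_t-\cL_X)(\p_t+\cL_X)$. Each factor is inverted by integration along the flow of $X$, which preserves $\Omega_0$, and the inverses commute with time translations. Hence
\begin{equation}\label{west}
\gamma\|U_w\|_{\cX^s}\le C_s\big(\|\Box w\|_{\cX^s}+N_{s+d}\|\Box w\|_{\cX^2}\big),\qquad\gamma\ge C_s.
\end{equation}
By \eqref{RX}, \eqref{west} and Proposition \ref{scalar}, a Neumann series solves \eqref{red} uniquely in each $\cX^s$, for large $\gamma$. For $s=2$ it gives $\|U\|_{\cX^2}\le C\|F\|_{\cX^2}$, uniformly in the neighborhood and for all large $\gamma$.

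Letting $\gamma\to\infty$ in this bound shows that the solution vanishes as long as the sources do. Applied to a compactly supported extension of a solution on $[0,T]$, it gives uniqueness on $[0,T]$.

It remains to prove \eqref{tameest}. Let $s=2+2k$. For large $t$ the system is autonomous and decoupled, with $Y=0$. There the usual energy inequality bounds the growth rate of the $\mathbf H^s$ norms in terms of $s$ and $N_d$. So $U\in\cX^s$ for $\gamma\ge C_s$. We have
\[
[\ang\nabla^{2k},Y^2]=2[\ang\nabla^{2k},Y]Y+[Y,[\ang\nabla^{2k},Y]],
\]
and similarly for $X$. By Lemma \ref{tame}, the $\cX^2$ norm of $[L,\ang\nabla^{2k}]f$ is therefore at most $C_s(\|U\|_{\cX^s}+N_{s+d}\|U\|_{\cX^2})$. Apply Proposition \ref{scalar}, with index $2$, to $\ang\nabla^{2k}f$, and add \eqref{west}. We obtain
\[
\|U\|_{\cX^s}\le C_s(\epsilon+\gamma^{-1})\|U\|_{\cX^s}+C_s\big(\|F\|_{\cX^s}+N_{s+d}\|F\|_{\cX^2}\big).
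\]
The first term is absorbed by a choice of $\epsilon$ and $\gamma$ that is uniform in the neighborhood.

On bounded time intervals, $\|U\|_{\cX^s}$ controls $(w,f)$ in $H^{1/2}_t\mathbf H^{s-1}$. The equations \eqref{red} express $\p_t^2(w,f)$ through tame operators of order two on $(w,f)$ and of order zero on $\p_t(w,f)$. By induction, each time derivative on $[0,T]$ costs one space derivative. Interpolation and the Sobolev embedding then give \eqref{tameest}.
\end{proof}

\section{Construction of the solution}\label{s6}

We use the Nash--Moser theorem in the form of \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. Let $\Phi$ be a smooth tame map on an open subset of a tame Fr\'echet space, with values in another such space. If the derivative of $\Phi$ is invertible at each point, and the inverses form a continuous tame family, then $\Phi$ is locally invertible with smooth tame inverse. Spaces of smooth functions on $\overline\Omega_0$ or $[0,T]\times\overline\Omega_0$, with the $C^k$ norms, are tame. So are the subspaces defined by the linear boundary conditions below.

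\begin{proof}[Proof of Theorem \ref{main}: sufficiency]
Let the state $\vd^0$ satisfy \eqref{S}.

\textbf{Step 1.} Existence and smooth dependence.

Write
\[
\eta=\eta_0+t\eta_1+\int_0^t(t-t')v(t')\,dt',\qquad p=p'+\mathrm{Ext}\,\hat p(\eta),
\]
where $v_3=0$ on $\Gamma^-$, $p'=0$ on $\Gamma$, and $\mathrm{Ext}$ is a fixed extension operator. The initial and boundary conditions then hold identically. Put $W=(v,p')$, and let $\Phi(W,\vd)$ be the pair of left sides in \eqref{lag}. We let $\vd$ range over all nearby triples that satisfy the linear boundary conditions, without the divergence constraints. By Lemma \ref{tame}, $\Phi$ is smooth tame.

At $\vd=\vd^0$, differentiate \eqref{lag} $k$ times at $t=0$. This gives a mixed problem for $\Delta\p_t^kp$, whose data involve only $\p_t^j\eta$ with $j\le k+1$ and $\p_t^jp$ with $j<k$. It determines $\p_t^kp$, and then $\p_t^{k+2}\eta$. So the Taylor series of a solution is uniquely determined. By Borel's lemma, there is $W^a$ such that $\Phi^a=\Phi(W^a,\vd^0)$ vanishes to infinite order at $t=0$.

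Choose $T$ as in Section \ref{s5}. By Section \ref{s3} and Proposition \ref{linear}, $\p_W\Phi$ is invertible near $(W^a,\vd^0)$, with tame inverses. Their continuity follows from the resolvent identity. Hence $(W,\vd)\mapsto(\Phi(W,\vd),\vd)$ is a local diffeomorphism with smooth tame inverse.

Extend $\Phi^a$ by zero to $t<0$. For small $T'>0$, the translate $\Phi^a(\cdot-T')$ is close to $\Phi^a$ in $C^\infty$ and vanishes on $[0,T']$. So the preimage of $(\Phi^a(\cdot-T'),\vd)$ solves \eqref{lag} on $[0,T']$, for all $\vd$ near $\vd^0$. It is a smooth tame function of $\vd$, which implies \eqref{holder} with $\vartheta=1$.

If $\vd$ is a state, then $\p_t\det\nabla\eta$ vanishes at $t=0$, and hence for all $t$. Therefore $\vu=\p_t\eta\circ\eta^{-1}$, $\vh=X\eta\circ\eta^{-1}$ and $p\circ\eta^{-1}$ solve \eqref{mhd}--\eqref{wall}. After shrinking $T'$ and the neighborhood, \eqref{S} holds along these solutions.

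\textbf{Step 2.} Uniqueness.

Let $W_1$ be the solution just constructed, and let $W_2$ be another smooth solution with the same state. Their difference is flat at $t=0$. Apply Step 1 with $W^a=W_1$. If $\chi_0$ is a cutoff equal to one on $[0,1]$, then $W_\delta=W_1+\chi_0(t/\delta)(W_2-W_1)$ tends to $W_1$ in $C^\infty$ as $\delta\to0$. Moreover, $\Phi(W_\delta)$ vanishes on $[0,\delta]$.

For small $\delta$, the path $\kappa\mapsto\Phi^{-1}(\kappa\Phi(W_\delta))$, $0\le\kappa\le1$, joins $W_1$ to $W_\delta$. Its derivative vanishes on $[0,\delta]$, by Proposition \ref{linear}. Thus $W_1=W_2$ on $[0,\delta]$. The argument can be restarted at any time up to which the solutions agree, so they agree throughout.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coil}]
The tangential field $\hh|_\Gamma$ defines a closed one-form without zeros. By Calabi's theorem \cite{Ca}, such a form is harmonic for some metric. Its Hodge dual in that metric is a closed one-form $\omega_0$ that is nowhere collinear with it.

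Consider the curl-free and divergence-free fields in $\Omega_0^+$ that are tangent to $\Gamma$. Their traces on $\Gamma$ realize every cohomology class. They also approximate every exact form in $C^\infty$. To see this, let a distribution $u$ on $\Gamma$ annihilate all harmonic functions with $\p_\vn\psi=0$ on $\Gamma$. The harmonic function with Neumann data $u$ on $\Gamma$ and zero Dirichlet data on $\Gamma^+$ then has zero Neumann data on $\Gamma^+$ as well. By unique continuation, $u=0$.

So there is such a field $\hat\vk$ whose trace is close to $\omega_0$. In particular, $\hat\vk\cdot\vq\ne0$ on $\Sigma$. Adding $\omega t\,\hat\vk\times\vn$ to $\vJ$ adds $\omega\hat\vk$ to both $\vk^+$ and $\vk^-$ at $t=0$. For large $\omega$ we get $\fe>0$ on $\Sigma$, and Theorem \ref{main} applies.
\end{proof}

\section{Necessity of the stability condition}\label{s7}

\begin{lemma}\label{lower}
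Let $x_0\in\Gamma$. By changing $\vh_0$ on a compact subset of $\Omega_0$, one can lower $\fa(x_0)$ by any prescribed positive amount. The change is small in $C^\infty$ if the amount is small. It does not affect $\Sigma$ or $\fe$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the Poisson kernel with pole $x_0$ and zero Neumann data on $\Gamma^-$. We have $\Delta p=\p_i\p_j(h_ih_j-u_iu_j)$. So adding $\epsilon\vv$ to $\vh_0$, with $\vv\in C_c^\infty(\Omega_0)$ divergence free, lowers $\fa(x_0)$ by
\[
2\epsilon\int\nabla^2\mathcal P(\vh_0,\vv)+\epsilon^2\int\nabla^2\mathcal P(\vv,\vv).
\]
The Hessian of $\mathcal P$ is traceless and not identically zero. So it has a positive eigenvalue at some point, with eigenvector $\mathbf e'\times\mathbf e''$, where $\mathbf e',\mathbf e''$ are orthonormal. Take $\vv=\curl(\chi\sin(M\mathbf e'\cdot x)\mathbf e'')$, with $\chi$ supported near that point and $M$ large. Then the second integral is positive. It remains to choose the sign of $\epsilon$ so that the first term is nonnegative.
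\end{proof}

\begin{proof}[Proof of Theorem \ref{main}: necessity]
Suppose that the problem is well-posed at a state, and that \eqref{S} fails at $(x_0,\vq)\in\Sigma$. Write $\vk^\pm\cdot\vq=\alpha\pm\beta$, so that $|\alpha|\le|\beta|$.

\textbf{Step 1.} Reduction to a strict inequality.

Well-posedness is an open condition, so we may perturb $\vh_0$. By Lemma \ref{lower}, we may assume
\[
\fa(x_0)+\sqrt{\beta^2-\alpha^2}=-\omega^2,\qquad\omega>0.
\]
Multiplying $\vh_0$ by $1+\epsilon$ multiplies $\beta$ by $1+\epsilon$ and does not change $\alpha$. Hence we may also assume that either $|\alpha|<|\beta|$ or $\alpha=\beta=0$. Let $(\eta,p)$ be the smooth solution issuing from this state, and consider \eqref{lin} around it.

\textbf{Step 2.} The leading operators.

Choose coordinates $(y',y_3)$ centered at $x_0$, in which $\Omega_0=\{y_3<0\}$ and $G$ is the identity at $t=0$, $y=0$. Consider wave packets
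\begin{equation}\label{packet}
e^{i\vq\cdot y'/\hbar^2}u(t/\hbar,y'/\hbar,y_3/\hbar^2).
\end{equation}
Since $\vq\cdot b=\vq\cdot Y=0$ at the origin, $\hbar\cL_X$ and $\hbar Y$ act on the profile $u$, to leading order, as $i\sS$ and $i(\sY_0+\alpha t)$. Here
\[
\sS=b(0)\cdot D_{y'}+y'\cdot\nabla'(b\cdot\vq)(0),\qquad\sY_0=Y(0)\cdot D_{y'}+y'\cdot\nabla'(Y\cdot\vq)(0),
\]
and $i[\sS,\sY_0]=\beta$. Put
\[
\Box_0=\p_t^2+\sS^2,\qquad L_0=\Box_0+(\sY_0+\alpha t)^2+\fa(x_0).
\]
We claim that there is a space $\cV$ of rapidly decreasing smooth functions on $[0,\infty)\times\R^2$ with the following properties:
\begin{itemize}
\item $\cV$ is stable under differential operators with polynomial coefficients;
\item $\Box_0$ and $L_0$ map $\cV$ onto $\cV$;
\item $\cV$ contains a solution of $L_0u_0=0$ with $u_0|_{t=0}\neq0$.
\end{itemize}
We may make a metaplectic change of variables from $y'$ to $r=(r_1,r_2)$, since it preserves the Schwartz space $\mathcal S$ and the polynomial differential operators.

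If $\alpha=\beta=0$, we can make $\sS$ and $\sY_0$ multiplications by linear functions of $r$. On a small ball around $r=0$, the function $\omega(r)=(\omega^2-\sS^2-\sY_0^2)^{1/2}$ is smooth and positive. Let $\cV$ consist of the products of $e^{-\omega(r)t}$ with polynomials in $t$ whose coefficients are test functions on this ball. The three properties follow by solving ordinary differential equations in $t$.

If $|\alpha|<|\beta|$, we can make $\sS=r_1$ and $\sY_0=-\beta D_{r_1}$. Put $v=\alpha/\beta$. Conjugation by $e^{itv\sS}$ makes both operators autonomous. With $\tau$ in place of $D_t$, they become
\begin{align*}
\Box_0(\tau)&=r_1^2-(\tau+vr_1)^2,\\
L_0(\tau)&=(1-v^2)\Big(r_1-\frac{v\tau}{1-v^2}\Big)^2+\beta^2D_{r_1}^2+\fa(x_0)-\frac{\tau^2}{1-v^2}.
\end{align*}
The first two terms of $L_0(\tau)$ form a shifted harmonic oscillator with lowest eigenvalue $\sqrt{\beta^2-\alpha^2}$. So at $\tau_0=i\omega\sqrt{1-v^2}$, the kernel of $L_0(\tau_0)$ contains a Gaussian in $r_1$ times any Schwartz function of $r_2$. Near $\tau_0$, the inverse $\Box_0(\tau)^{-1}$ is holomorphic on $\mathcal S$. The inverse $L_0(\tau)^{-1}$ is meromorphic on $\mathcal S$, by the analytic Fredholm theorem in the variable $r_1$.

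Let $\cV=e^{itv\sS}e^{i\tau_0t}\mathcal S[t]$, where $\mathcal S[t]$ denotes polynomials in $t$ with Schwartz coefficients. After the conjugation, its elements are the residues at $\tau_0$ of $e^{it\tau}\hat u(\tau)$, with $\hat u$ meromorphic. Applying the above inverses to $\hat u$ proves surjectivity. This establishes the claim.

\textbf{Step 3.} A decaying solution of the adjoint system.

Define $\ell^*$ so that $\Box-\ell^*$ is the formal adjoint of $\Box-\ell$. It has the same form as $\ell$. We look for $\zeta^*=w+\hbar^2d\varphi$ and $\pi^*=-\hbar^2\Box\varphi$ satisfying
\[
\hbar^2\Box w=\hbar^2\ell^*(\zeta^*),\qquad\hbar^4\Delta\varphi=-\hbar^2\dv w,\qquad\hbar^2\Box\varphi+\cA\zeta^*_\vn=0\ \text{ on }\Gamma.
\]
We take $w$ and $\varphi$ of the form \eqref{packet}, with profiles $\sum\hbar^jw_j$ and $\sum\hbar^j\varphi_j$ whose terms lie in $\cV[y_3]e^{y_3}$.

By Taylor's formula for the coefficients and for the symbol of $\cN_+^{-1}$, all the operators act on profiles as asymptotic series in $\hbar$. The terms of these series are differential operators with polynomial coefficients. The operator $\hbar^2\ell^*$ is $O(\hbar)$, and the leading part of $\cA$ is $\fa(x_0)+(\sY_0+\alpha t)^2$.

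At order $j$, the first equation prescribes $\Box_0w_j$ in terms of earlier profiles, and we solve it for $w_j$. The second then prescribes $(\p_3^2-1)\varphi_j$. This determines $\varphi_j$ up to a term $u_je^{y_3}$ with $u_j\in\cV$. The third then prescribes $L_0u_j$. All these equations can be solved by Step 2, starting from $w_0=0$ and $\varphi_0=u_0e^{y_3}$.

Truncate the series at a high order, and cut off near $t=0$, $y=0$. For any $M$, we obtain bounded functions $(\zeta^*,\pi^*)$ that vanish near $t=T$ and near $\Gamma^-$. They solve the homogeneous system \eqref{lin}, with $\ell^*$ in place of $\ell$, up to errors $O(\hbar^M)$ in any fixed $C^k$ norm. Moreover,
\[
\|\zeta^*(0)\|_{L^2}^2\approx\hbar^4,\qquad\|\zeta^*(0)\|_{C^k}\lesssim\hbar^{-2k}.
\]

Now let $(\zeta,\pi)$ solve \eqref{lin} with $\zeta(0)=0$. Pair the first equation with $\zeta^*$ and integrate by parts. The boundary terms containing $\cA$ cancel, because $\cA$ is symmetric. We are left with
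\begin{equation}\label{pair}
\Big|\int_{\Omega_0}\p_t\zeta(0)\cdot\overline{\zeta^*(0)}\Big|\lesssim\|(F,F',F'')\|_{C^0}+\hbar^M\|(\zeta,\pi)\|_{C^0}.
\end{equation}

\textbf{Step 4.} The contradiction.

Take the real or the imaginary part of $\zeta^*(0)$, whichever is larger in $L^2$. Correct it by a gradient of size $O(\hbar^M)$ to obtain a divergence-free field $\vv$ tangent to $\Gamma^-$. Replace $\vu_0$ by $\vu_0+\hbar^{M_1}\vv$, where $M_1>2k$, and let $(\eta',p')$ be the corresponding solution. By \eqref{holder},
\[
\Theta:=\|\eta'-\eta\|_{C^3}\lesssim\hbar^{\vartheta(M_1-2k)}.
\]
By \eqref{lag} and the boundary condition, $p'-p$ and its spatial gradient are $O(\Theta)$.

Define $(\zeta,\pi)$ from the differences $(\eta'-\eta,p'-p)$. Taylor's formula and Schauder estimates for the vacuum field show that they solve \eqref{lin} with $\|(F,F',F'')\|_{C^0}\lesssim\Theta^2$. Also $\zeta(0)=0$ and $\p_t\zeta(0)=\hbar^{M_1}\vv$. So \eqref{pair} gives
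\[
\hbar^{M_1+4}\lesssim\hbar^{2\vartheta(M_1-2k)}+\hbar^M.
\]
Since $2\vartheta>1$, we can choose $M_1$ with $2\vartheta(M_1-2k)>M_1+4$, and then $M>M_1+4$. Letting $\hbar\to0$ gives a contradiction. This completes the proof of Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989).

\bibitem{BN} E. Bernardi and T. Nishitani, \emph{Geometric results for hyperbolic operators with spectral transition of the Hamilton map}, arXiv:2505.21078.

\bibitem{Ca} E. Calabi, \emph{An intrinsic characterization of harmonic one-forms}, in Global Analysis (Papers in Honor of K. Kodaira), 1969.

\bibitem{Eb} D. Ebin, \emph{The equations of motion of a perfect fluid with free boundary are not well posed}, Comm. Partial Differential Equations 12 (1987).

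\bibitem{Gu} X. Gu, \emph{Well-posedness of axially symmetric incompressible ideal magnetohydrodynamic equations with vacuum under the Rayleigh-Taylor sign condition}, arXiv:1712.02152.

\bibitem{GW} X. Gu and Y. Wang, \emph{On the construction of solutions to the free-surface incompressible ideal magnetohydrodynamic equations}, J. Math. Pures Appl. 128 (2019).

\bibitem{Ha} R. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982).

\bibitem{HL1} C. Hao and T. Luo, \emph{A priori estimates for free boundary problem of incompressible inviscid magnetohydrodynamic flows}, Arch. Ration. Mech. Anal. 212 (2014).

\bibitem{HL2} C. Hao and T. Luo, \emph{Ill-posedness of free boundary problem of the incompressible ideal MHD}, Comm. Math. Phys. 376 (2020).

\bibitem{Ho1} L. H\"ormander, \emph{The Cauchy problem for differential equations with double characteristics}, J. Analyse Math. 32 (1977).

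\bibitem{Ho2} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru and M. A. Taylor, \emph{Sharp well-posedness for the free boundary MHD equations}, arXiv:2412.15625.

\bibitem{IP} V. Ivrii and V. Petkov, \emph{Necessary conditions for the Cauchy problem for non-strictly hyperbolic equations to be well posed}, Uspekhi Mat. Nauk 29 (1974).

\bibitem{Iw} N. Iwasaki, \emph{The Cauchy problem for effectively hyperbolic equations (general case)}, J. Math. Kyoto Univ. 25 (1985).

\bibitem{LL} L. Landau and E. Lifshitz, \emph{Quantum Mechanics: Non-relativistic Theory}, 3rd ed., Pergamon, 1977.

\bibitem{La1} D. Lannes, \emph{Well-posedness of the water-waves equations}, J. Amer. Math. Soc. 18 (2005).

\bibitem{La2} D. Lannes, \emph{Sharp estimates for pseudo-differential operators with symbols of limited smoothness and commutators}, J. Funct. Anal. 232 (2006).

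\bibitem{LNT} N. Lerner, T. Nguyen and B. Texier, \emph{The onset of instability in first-order systems}, J. Eur. Math. Soc. 20 (2018).

\bibitem{Li} H. Lindblad, \emph{Well-posedness for the motion of an incompressible liquid with free surface boundary}, Ann. of Math. 162 (2005).

\bibitem{LiLu} S. Liu and T. Luo, \emph{On the 2D plasma-vacuum interface problems for ideal incompressible MHD}, arXiv:2503.23336.

\bibitem{LX} S. Liu and Z. Xin, \emph{On the free boundary problems for the ideal incompressible MHD equations}, arXiv:2311.06581.

\bibitem{Me} G. M\'etivier, \emph{Remarks on the well-posedness of the nonlinear Cauchy problem}, Contemp. Math. 368 (2005).

\bibitem{MTT} A. Morando, Y. Trakhinin and P. Trebeschi, \emph{Well-posedness of the linearized plasma-vacuum interface problem in ideal incompressible MHD}, Quart. Appl. Math. 72 (2014).

\bibitem{Ni1} T. Nishitani, \emph{Cauchy Problem for Differential Operators with Double Characteristics}, Lecture Notes in Math. 2202, Springer, 2017.

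\bibitem{Ni2} T. Nishitani, \emph{On the Cauchy problem for differential operators with double characteristics, transition from effective to non-effective characteristics}, arXiv:1601.07688.

\bibitem{ST} P. Secchi and Y. Trakhinin, \emph{Well-posedness of the plasma-vacuum interface problem}, Nonlinearity 27 (2014).

\bibitem{SWZ} Y. Sun, W. Wang and Z. Zhang, \emph{Well-posedness of the plasma-vacuum interface problem for ideal incompressible MHD}, Arch. Ration. Mech. Anal. 234 (2019); arXiv:1705.00418.

\bibitem{Su} B. Suydam, \emph{Stability of a linear pinch}, Proc. Second U.N. Conference on the Peaceful Uses of Atomic Energy, vol. 31, 1958.

\bibitem{Ta} M. E. Taylor, \emph{Partial Differential Equations II}, Springer, 1996.

\bibitem{Tr1} Y. Trakhinin, \emph{On the well-posedness of a linearized plasma-vacuum interface problem in ideal compressible MHD}, J. Differential Equations 249 (2010).

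\bibitem{Tr2} Y. Trakhinin, \emph{On well-posedness of the plasma-vacuum interface problem: the case of non-elliptic interface symbol}, arXiv:1512.01177.

\bibitem{Tr3} Y. Trakhinin, \emph{On violent instability of a plasma-vacuum interface for an incompressible plasma flow and a nonzero displacement current in vacuum}, arXiv:1812.08675.

\bibitem{We} E. Weibel, \emph{Dynamic stabilization of a plasma column}, Phys. Fluids 3 (1960).

\bibitem{Zh} W. Zhao, \emph{Local well-posedness of the plasma-vacuum interface problem for the ideal incompressible MHD}, J. Differential Equations 381 (2024).

\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
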